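\documentclass[a4paper, 11pt, parskip=half]{scrartcl}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Flb}{\overline{\mathbb{F}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\pr}{\mathsf{p}}
\DeclareMathOperator{\GL}{GL}
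\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\simil}{sim}

\begin{document}

\title{Excursion operators for definite symplectic groups over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a totally real field, let $G$ be an inner form of $\PGSp_{2n}$ over $F$ that is compact at infinity, and let $\ell>n$ be a prime above which $G$ is split. We construct the excursion operators of V.~Lafforgue on the integral $\ell$-adic completed cohomology of $G$, and show that they are unique. As a consequence, the space of automorphic forms on $G$ has a canonical decomposition indexed by conjugacy classes of $\GSpin_{2n+1}$-valued Galois representations, both in characteristic $0$ and modulo $\ell$. We give an example in which this decomposition is strictly finer than the decomposition into Hecke eigenspaces.
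\end{abstract}

\section{Introduction}

A semisimple Galois representation valued in $\GL_n$ is determined by the conjugacy classes of its Frobenius elements. For other reductive groups this can fail: two homomorphisms may be conjugate element by element without being conjugate \cite{Lar}. Hecke operators then cannot tell the two parameters apart, and automorphic multiplicities increase \cite{Bla}. Over function fields, V.~Lafforgue \cite{Laf} overcame this problem by enlarging the Hecke algebra to an algebra of \emph{excursion operators}, which are indexed by tuples of Galois elements. Their generalised eigenspaces decompose the cusp forms according to global parameters. His construction uses moduli of shtukas, which have no counterpart over number fields. A similar action is nevertheless expected there, as part of the conjectures of Zhu \cite{Zhu} and Emerton--Gee--Hellmann \cite{EGH}.

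In this paper, we construct excursion operators over number fields for definite symplectic groups. Let $F$ be a totally real field with absolute Galois group $\Gamma$, let $n\ge 2$, and let $G$ be an inner form of $\PGSp_{2n}$ over $F$ with $G(F\otimes\mathbb{R})$ compact. Put $\hG=\GSpin_{2n+1}$. Let $\cC$ be the completed cohomology of $G$ with coefficients in $\cO=W(\mathbb{F}_{\ell^2})$. It is the union, over tame levels $K$, of the spaces $\cC(K)$ of continuous functions $G(F)\backslash G(\A_F^\infty)/K\to\cO$. For $v$ outside a finite set of places $S(K)$, each class function $f\in\cO[\hG]^{\hG}$ gives a Hecke operator $h_{f,v}$ on $\cC(K)$. We prove the following theorem.

\begin{theorem}\label{main}
Let $\ell>n$ be a prime such that $G$ is split at the places above $\ell$. There is a unique continuous $\hG$-pseudocharacter $\Theta$ of $\Gamma$, with values in a commutative ring of $\cO[G(\A_F^\infty)]$-linear endomorphisms of $\cC$, that has the following property: for every $K$ and every $v\notin S(K)$, the action of $\Theta$ on $\cC(K)$ is unramified at $v$ and
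$$\Theta(f)(\Frob_v)=h_{f,v}\qquad\text{for all } f\in\cO[\hG]^{\hG}.$$
\end{theorem}

The excursion operators are the values $\Theta(b)(\gamma_1,\ldots,\gamma_r)$, for $b\in\cO[\hG^r]^{\hG}$ and $\gamma_i\in\Gamma$. We impose no condition on the level or on any residual representation. The proof uses the work of Kret--Shin \cite{KS} and therefore relies, as they do, on Arthur's classification \cite{Art}.

\subsection{The decomposition by global parameters}

Fix an isomorphism $\Qlb\cong\mathbb{C}$, and let $\cA$ be the space of automorphic forms on $G(\A_F)$, of all weights and levels. By a \emph{parameter} we mean a conjugacy class of continuous semisimple homomorphisms $\sigma:\Gamma\to\hG(\Qlb)$ that are unramified almost everywhere.

\begin{theorem}\label{decomposition}
Let $\ell$ be as in Theorem~\ref{main}. There is a canonical decomposition of $G(\A_F)$-representations
$$\cA=\bigoplus_\sigma\cA_\sigma,$$
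indexed by parameters, where $\cA_\sigma$ is the subspace on which every $\Theta(b)(\gamma_1,\ldots,\gamma_r)$ has generalised eigenvalue $b(\sigma(\gamma_1),\ldots,\sigma(\gamma_r))$. Moreover:
\begin{enumerate}
\item If $\cA_\sigma^K\neq0$ and $v\notin S(K)$, then $\sigma$ is unramified at $v$ and $h_{f,v}$ acts on $\cA_\sigma^K$ by $f(\sigma(\Frob_v))$.
\item If $\chi$ is a quadratic character of $\Gamma$, then multiplication by $\chi\circ\simil$ maps $\cA_\sigma$ onto $\cA_{\sigma\otimes\chi}$.
\item If $\cA_\sigma\ne0$, then $\cA_{\sigma'}\neq0$ for every parameter $\sigma'$ that has the same semisimple Frobenius classes as $\sigma$ at almost all places.
\end{enumerate}
The space $\cC\otimes_\cO\Flb$ of mod $\ell$ automorphic forms has a decomposition of the same kind, indexed by continuous semisimple homomorphisms $\Gamma\to\hG(\Flb)$ up to conjugacy.
\end{theorem}

For $n\geq3$, element-conjugacy does not imply conjugacy in $\Spin_{2n+1}$; see \cite{Lar} and, for $n=3$, \cite{CG}. The effect on multiplicities for split $\GSp_{2n}$ appears in the work of Xu \cite{Xu}. In Section~\ref{example}, we exhibit distinct non-zero summands $\cA_\sigma$ and $\cA_{\sigma'}$ with the same Hecke eigenvalues. Thus the operators of Theorem~\ref{main} need not lie in the completed Hecke algebra.

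The closest earlier result is that of Kret--Shin \cite{KS}, who attach parameters to forms with a Steinberg component. Those parameters are determined by their Frobenius classes. Berger--Weiss \cite{BW} use Lafforgue pseudocharacters to take $\ell$-adic limits of parameters for unitary groups, where they show that class functions generate all the invariants. They point out that their method stops when further invariants are needed. To our knowledge, Theorem~\ref{main} is the first construction of the operators attached to such further invariants over a number field.

\subsection{Our method}

We first show that forms that are Steinberg at a place above $\ell$ are dense in $\cC$. This is analogous to the density of supercuspidal forms, proved by Emerton--Pa\v{s}k\=unas \cite{EP} and Fintzen--Shin \cite{FS}. The results of \cite{KS} therefore define each excursion operator on a dense subspace. The problem is to prove that it is bounded and preserves integrality. On the dense subspace it is locally a quotient of two Hecke operators, but the denominator can be arbitrarily small.

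To control the denominator, we add tame ramification at auxiliary primes, as in the method of Taylor--Wiles \cite{TW}. We choose the primes so that their Frobenius elements approximate the $\gamma_i$, up to powers of a single element of $\Gamma$. A result in the invariant theory of the spin group then writes the excursion operator as an integral operator divided by a fixed polynomial in a diamond operator. We do this for two disjoint sets of primes. The two denominators involve independent variables, and the completed cohomology is free over the group ring of the diamond operators. As in Hartogs' theorem, it follows that the operator has no pole.

\section{Preliminaries}

\subsection{Notation}

Throughout, $\ell$ is as in Theorem~\ref{main}; in particular, it is odd. We put $E=\cO[1/\ell]$ and fix a place $\lambda\mid\ell$ of $F$. Class field theory and Frobenius elements are normalised as in \cite{KS}. We write $\simil$ for the similitude character, which on $G$ is defined modulo squares.

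\subsection{The general spin group}\label{spin}

We regard $\hG$ as a split group over $\cO$, with split maximal torus $T$ and Weyl group $W$. The order $|W|=2^nn!$ is a unit in $\cO$. The spinor norm $\cN$ and the standard representation $\std$ identify $\hG/\{\pm1\}$ with $\GL_1\times\SO_{2n+1}$.

The weights of the standard module $V$ are $e_i\in\Z^n$ for $-n\le i\le n$, where $e_1,\ldots,e_n$ is the usual basis, $e_0=0$ and $e_{-i}=-e_i$. The roots are the $e_i-e_j$ with $i\neq\pm j$. The weights of the spin module $\sS$ are indexed by $\mu\in\{\pm\frac12\}^n$. All weight spaces have rank one, and we write $\pr_i$ and $\pr_\mu$ for the projections onto them. Let $X_\alpha$ be the root vectors of a Chevalley basis. Since $2\in\cO^\times$, the structure constants are units, and $X_\alpha$ gives an isomorphism between any two weight spaces of $V$, or of $\sS$, whose weights differ by $\alpha$. We have
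\begin{equation}\label{spintrace}
2\tr_\sS(x)^2=\cN(x)\det(1+\std x).
\end{equation}

Let $\nu$ be the cocharacter of $T\cap\Spin_{2n+1}$ with $\langle e_i,\nu\rangle=2^i$ for $1\le i\le n$. It is a primitive element of the cocharacter lattice. Put
$$\delta(z)=\prod_{d=1}^{2^{n+1}}(z^d-1).$$
If $\delta(z)$ is invertible, then so are the differences between the eigenvalues of $\nu(z)$ on $V$, and likewise on $\sS$.

\subsection{Lafforgue pseudocharacters}

\begin{definition}[{\cite[\S11]{Laf}}]
A \emph{$\hG$-pseudocharacter} of $\Gamma$ over a commutative $\cO$-algebra $R$ is a family of $\cO$-algebra maps $\Theta:\cO[\hG^r]^{\hG}\to\mathrm{Map}(\Gamma^r,R)$, for $r\geq1$, that is compatible with permuting, repeating and omitting variables, and with multiplying two adjacent variables. It is \emph{continuous} if every $\Theta(b)$ is continuous.
\end{definition}

A homomorphism $\sigma:\Gamma\to\hG(R)$ gives the pseudocharacter $\Theta(b)(\gamma)=b(\sigma(\gamma))$, where $\gamma\in\Gamma^r$. If $R$ is $\Qlb$ or $\Flb$, then this is a bijection from conjugacy classes of continuous semisimple (that is, $\hG$-completely reducible) homomorphisms to continuous pseudocharacters \cite[Proposition 11.7]{Laf}, \cite[Theorem 4.5, Proposition 4.7]{BHKT}.

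A \emph{trace polynomial} is an element of the $\cO$-subalgebra of $\cO[\hG^r]^{\hG}$ generated by class functions of words in the variables. Translation by $\{\pm1\}^r$ grades $\cO[\hG^r]$ by $(\Z/2)^r$. We call this grading the \emph{parity}, and call functions of parity $0$ \emph{even}.

\subsection{Completed cohomology}

Put $G_\ell=G(F\otimes\Q_\ell)$. A \emph{tame level} is a compact open subgroup $K=\prod K_v$ of $G(\A_F^{\infty,\ell})$. Let $S(K)$ consist of the infinite places and all places above the following rational primes: $2$, $\ell$, those ramified in $F$, and those below a place at which $K_v$ is not hyperspecial.

If $\pi$ is an automorphic representation with $\pi^K\neq0$ and $v\notin S(K)$, let $c_v(\pi)\in\hG(\Qlb)$ be the Satake parameter of the representation $\pi_v\otimes|\simil|^{n(n+1)/4}$ of $\GSp_{2n}(F_v)$. Since $\cO$ contains a square root of the norm of $v$, the Satake isomorphism gives an $\cO$-valued Hecke operator $h_{f,v}$ with eigenvalue $f(c_v(\pi))$ on each such $\pi$.

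For an algebraic representation $\xi$ of $\mathrm{Res}_{F/\Q}G$ over $\Qlb$, there is a $G(\A_F^\infty)$-equivariant isomorphism
\begin{equation}\label{classical}
\Hom_{G(F\otimes\mathbb{R})}(\xi,\cA)\cong\varinjlim_{P}\Hom_P(\xi,\cC\otimes\Qlb),
\end{equation}
where $P$ runs over the compact open subgroups of $G_\ell$ \cite[\S3.2]{Eme}. This is how endomorphisms of $\cC$ act on $\cA$. We write $\cC(K)[\pi]\subset\cC(K)\otimes\Qlb$ for the span of the images of the $K$-invariant, $\pi$-isotypic elements of \eqref{classical}. Rings of endomorphisms of $\cC(K)$ and of $\cC$ carry the topology of pointwise convergence.

\subsection{Galois representations attached to Steinberg forms}

Let $\cX(K)$ be the set of automorphic representations $\pi$ of $G(\A_F)$, of any weight, such that $\pi^K\ne0$ and $\pi_\lambda$ is an unramified twist of the Steinberg representation.

By duality, $\nu$ is a character of a split maximal torus of $\PGSp_{2n}$. If $G$ is split at a finite place $q$ with residue field $k_q$, then $\nu$ induces a surjection $\nu:\mathrm{Iw}_q\to k_q^\times$ from an Iwahori subgroup.

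\begin{theorem}[Kret--Shin]\label{KS}
For each $\pi\in\cX(K)$, there is a continuous homomorphism $\rho_\pi:\Gamma\to\hG(\Qlb)$, unique up to conjugacy, with the following properties.
\begin{enumerate}
\item If $v\notin S(K)$, then $\rho_\pi$ is unramified at $v$ and the semisimple part of $\rho_\pi(\Frob_v)$ is conjugate to $c_v(\pi)$. In particular, $\cN\circ\rho_\pi$ is a power of the cyclotomic character.
\item The Zariski closure of $\std\rho_\pi(\Gamma)$ is connected.
\item Suppose that $G$ is split at $q\nmid\ell$, and that $\mathrm{Iw}_q$ acts on a non-zero vector of $\pi_q$ by $\theta\circ\nu$, for a character $\theta$ of $k_q^\times$. View $\theta$ as a character of the inertia group $I_q$. Then $\std\rho_\pi(x)$ and $\std\nu(\theta(x))$ have the same characteristic polynomial for all $x\in I_q$.
\end{enumerate}
\end{theorem}

\begin{proof}
There is a cohomological cuspidal representation $\pi^*$ of $\PGSp_{2n}(\A_F)$ such that $\pi^*_\lambda$ is a twist of the Steinberg representation and $\pi_v^*\cong\pi_v$ at every finite place $v\neq\lambda$ where $G$ is split. This is the transfer of \cite[\S6]{KS}. Since we need it at ramified places, we recall the argument; compare \cite{Ham}.

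On both groups, take Lefschetz functions at $\lambda$ and at infinity. At each finite place where $G$ is not split, take the idempotent of a compact open subgroup that fixes a non-zero vector of $\pi_v$, together with a stable transfer of it. At the remaining places, take the same arbitrary function on both groups. By \cite[Lemmas 6.1 and 6.2]{KS}, the traces on the two discrete spectra agree up to a non-zero constant. By linear independence of characters, we may restrict to representations that agree with $\pi$ at the remaining places. These are not one-dimensional, so those that contribute are twists of Steinberg at $\lambda$. On $G$ they all contribute with the same sign. Hence some $\pi^*$ contributes on the split side, and it is cuspidal because it is tempered at $\lambda$.

Now \cite[Theorem A]{KS}, applied to $\pi^*\otimes|\simil|^{n(n+1)/4}$, gives $\rho_\pi$, its uniqueness, (1) and (2). It also identifies $\std\rho_\pi$ with the Galois representation attached to the transfer to $\GL_{2n+1}$ of a constituent of $\pi^*|_{\Sp_{2n}}$. This transfer is compatible with Arthur's local correspondence at every place \cite[Theorem 1.5.2]{Art}, \cite[\S2]{KS}, and the Galois representation satisfies local-global compatibility at $q$ \cite{Car}. In (3), $\pi_q$ is a subquotient of a principal series induced from a character extending $\theta\circ\nu$. Arthur's correspondence is compatible with cuspidal supports \cite{Mou}, and (3) follows.
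\end{proof}

At any one $\pi$, an invariant is a quotient of trace polynomials.

\begin{lemma}\label{ratio}
Let $b\in\cO[\hG^r]^{\hG}$ have a well-defined parity, let $\gamma\in\Gamma^r$ and let $\pi\in\cX(K)$. There exist $\gamma_0\in\Gamma$ and trace polynomials $\tau,\tau'$ in variables $x_0,\ldots,x_r$ such that $\tau b=\tau'$ in $\cO[\hG^{r+1}]$ and $\tau(\rho_\pi(\gamma_0,\gamma))\neq0$.
\end{lemma}

\begin{proof}
Let $u$ be the product of those variables among $x_1,\ldots,x_r$ in which $b$ is odd. Then $\tr_\sS(ux_0^2)\,b$ is an invariant function on $(\GL_1\times\SO_{2n+1})^{r+1}$. By Procesi's theorem on orthogonal invariants \cite{Pro}, it is a polynomial over $E$ in the $\cN(x_i)^{\pm1}$ and in traces of words on $V$. We take $\tau=\ell^k\tr_\sS(ux_0^2)$ with $k$ large. Squaring is dominant on the connected group of Theorem~\ref{KS}(2), and $\det(1+\std x)$ is non-zero at $x=1$. By \eqref{spintrace}, a suitable $\gamma_0$ exists.
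\end{proof}

\section{Density of Steinberg forms}

\subsection{Growth in the weight}

For a compact open subgroup $P\subset G_\ell$, put $\Lambda_P=\cO[[P]][1/\ell]$. Let $U_m\subset G_\ell$ be the principal congruence subgroup of level $\ell^m$, for $m\geq1$. It is a uniform pro-$\ell$ group, and $\Lambda_{U_m}$ is a noetherian domain \cite[Chapter 7]{DDMS}. Let $D$ be the dimension of $G_\ell$ over $\Q_\ell$.

Let $\cP_d$ be the space of $E$-valued polynomials of degree at most $d$ in the matrix coefficients of the action of $G_\ell$ on its $\Q_\ell$-Lie algebra. Under right translation, $\cP_d$ is an algebraic representation that contains the trivial representation exactly once. We have $\dim\cP_d\gg d^D$. The next proof compares growth in the weight with mod $\ell$ growth in the level, an idea due to Marshall \cite{Mar}.

\begin{lemma}\label{growth}
Let $M$ be a finitely generated $\Lambda_P$-module and let $U=U_{m_0}$ be contained in $P$. Then, as $d\to\infty$,
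$$\dim\Hom_{\Lambda_P}(M,\cP_d^\vee)=\Big(\frac{\rk_{\Lambda_U}M}{[P:U]}+o(1)\Big)\dim\cP_d.$$
\end{lemma}

\begin{proof}
Coordinates on the big cell identify $U$ with $\Z_\ell^D$, and the cosets of $U_{m_0+m}$ with the cosets of $\ell^m\Z_\ell^D$. In these coordinates, each element of $\cP_d$ is a polynomial of degree at most $Cd$ divided by a function that is $1$ modulo $\ell$, where $C$ is a constant. Choose the least $m$ with $\ell^m>Cd$. An $\cO$-valued polynomial of degree less than $\ell^m$ is an $\cO$-combination of products of binomial coefficients $\binom{x_i}{a_i}$ with $a_i<\ell^m$. By Lucas' theorem, its reduction modulo $\ell$ has period $\ell^m$. Hence the lattice of elements of $\cP_d$ that are $\cO$-valued on $U$ reduces to a subrepresentation of $(\cO/\ell)[U/U_{m_0+m}]$.

Let $x\in\Lambda_U$ be non-zero, scaled to be integral and non-zero modulo $\ell$. For the augmentation filtration, this finite group algebra has graded ring $(\cO/\ell)[Y_1,\ldots,Y_D]/(Y_i^{\ell^m})$. Its quotient by the leading form of $x$ has dimension $O(\ell^{m(D-1)})$. Therefore the kernel of $x$ on $\cP_d$ has dimension $O(d^{D-1})$, and by transposition the same holds on $\cP_d^\vee$. A module of rank $0$ is a quotient of a finite sum of modules $\Lambda_U/\Lambda_Ux$. This proves the lemma in rank $0$.

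Since $G$ is adjoint, $P$ has no non-trivial finite normal subgroup. So $(\cO/\ell)[[P]]$ is a prime ring \cite[Theorem A]{AB}, and hence so is $\Lambda_P$. The ring of fractions $Q$ of $\Lambda_P$ is therefore simple artinian, and $Q\otimes M^a\cong Q^{a'}$ for some integers $a>0$ and $a'\geq0$. Clearing denominators gives maps $\Lambda_P^{a'}\to M^a$ and $M^a\to\Lambda_P^{a'}$ whose kernels and cokernels have rank $0$. It follows that $a\rk_{\Lambda_U}M=a'[P:U]$ and that $a\dim\Hom(M,\cP_d^\vee)=(a'+o(1))\dim\cP_d$.
\end{proof}

\begin{proposition}\label{density}
An $\cO[G_\ell]$-linear map $\cC(K)\to\cC(K')$ that kills $\cC(K)[\pi]$ for every $\pi\in\cX(K)$ is zero.
\end{proposition}

\begin{proof}
Suppose not, and let $C'\subsetneq C=\cC(K)[1/\ell]$ be the kernel, which is a closed subrepresentation. For small $U$, the continuous dual $M$ of $C$ is a finite free $\Lambda_U$-module. The dual $M'$ of $C'$ is a proper quotient of $M$, so it has smaller rank. By duality \cite{ST}, $\Hom_P(\cP_d,C)=\Hom_{\Lambda_P}(M,\cP_d^\vee)$, and similarly for $C'$.

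Fix a compact open subgroup $P^\lambda$ of $\prod_{v\mid\ell,\,v\neq\lambda}G(F_v)$, and let $Z_d$ be the space of $P^\lambda$-invariants in
$$\varinjlim_P\big(\Hom_P(\cP_d,C)/\Hom_P(\cP_d,C')\big)\otimes\Qlb.$$
By \eqref{classical}, $Z_d$ is an admissible, unitarisable representation of $G(F_\lambda)$. It contains no unramified twist of the Steinberg representation. By strong approximation, its one-dimensional constituents come from forms of trivial weight, so their number is bounded independently of $d$.

Let $\phi$ run over the faces of a chamber in the building of $G(F_\lambda)$, with parahoric subgroups $P_\phi$. If $\pi_\lambda$ is irreducible and unitary, then $\sum_\phi(-1)^{\dim\phi}\dim\pi_\lambda^{P_\phi}$ vanishes unless $\pi_\lambda$ is an unramified twist of the trivial or the Steinberg representation, by a theorem of Casselman \cite[\S2]{Kot}. Hence $\sum_\phi(-1)^{\dim\phi}\dim Z_d^{P_\phi}$ is bounded. By Lemma~\ref{growth}, it is also equal to
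$$\Big(\beta\sum_\phi\frac{(-1)^{\dim\phi}}{\vol(P_\phi)}+o(1)\Big)\dim\cP_d$$
for some $\beta>0$. The sum defines the Euler--Poincar\'e measure, which is non-zero \cite[\S3.4]{Ser}. This is a contradiction.
\end{proof}

\subsection{Operators that are scalar on Steinberg forms}

\begin{definition}
Let $\cE(K)$ be the ring of $\cO[G_\ell]$-linear endomorphisms of $\cC(K)$ that act by a scalar on $\cC(K)[\pi]$ for every $\pi\in\cX(K)$.
\end{definition}

By Proposition~\ref{density}, we may identify $\cE(K)$ with a ring of $\Qlb$-valued functions on $\cX(K)$. In particular, it is commutative.

\begin{lemma}\label{ring}\mbox{}
\begin{enumerate}
\item The ring $\cE(K)$ is profinite and its group of units is open. Its topology is that of pointwise convergence on $\cX(K)$.
\item For $g\in G(\A_F^{\infty,\ell})$, the map $g:\cC(K)\to\cC(gKg^{-1})$ intertwines operators that are given by the same function. If $K'\subset K$, then $\cE(K')$ preserves $\cC(K)$, and restriction is a continuous map $\cE(K')\to\cE(K)$.
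\item If $\tau$ is a trace polynomial and $\gamma\in\Gamma^r$, then $\pi\mapsto\tau(\rho_\pi(\gamma))$ belongs to $\cE(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $\cO[G_\ell]$-linear endomorphism is determined by its action on the finite modules $(\cC(K)/\ell^s)^{U_m}$. So these endomorphisms form a profinite ring, in which $\cE(K)$ is closed. By compactness, the continuous injection of $\cE(K)$ into functions on $\cX(K)$ is a closed embedding. Suppose that $x\in\cE(K)$ is the identity on $(\cC(K)/\ell)^{U_1}$, and let $e$ be the idempotent $\lim x^{m!}$. Then $(1-e)\cC(K)/\ell$ has no non-zero vector fixed by the pro-$\ell$ group $U_1$, so $e=1$ and $x$ is a unit. This proves (1).

Translations by $g$ and the trace map $\cC(K')\to\cC(K)$ respect the subspaces attached to each $\pi$. So they commute with our operators, by Proposition~\ref{density}. As $\cC(K)$ is the saturation of the image of the trace map, we obtain (2).

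For (3), it is enough to treat a class function $f$ of one variable. If $\gamma=\Frob_v$ with $v\notin S(K)$, the required operator is $h_{f,v}$. The general case follows from (1) and the Chebotarev density theorem.
\end{proof}

We write $\tau(\gamma)\in\cE(K)$ for the element in (3). Our goal is to prove (3) for every invariant.

\section{Invariant theory of the spin group}

\subsection{Invariants of the maximal torus}

Let $A=\cO[\hG^m]$, with universal elements $x_1,\ldots,x_m$. In addition to the parity, $A$ has a $\Z^n$-grading from conjugation by $T$, which we call the \emph{degree}. The $(i,j)$ entry of a word on $V$ has degree $e_i-e_j$, and its $(\mu,\mu')$ entry on $\sS$ has degree $\mu-\mu'$.

Let $A^+$ be the even part of $A$. It is generated by the $\cN(x_a)^{\pm1}$ and the entries of the $x_a$ on $V$. Let $R$ be the degree $0$ part of $A$, and put $R^+=R\cap A^+$.

\begin{lemma}\label{even}
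The $\cO$-algebra $R^+$ is generated by the $\cN(x_a)^{\pm1}$ and the traces on $V$ of products of the $x_a^{\pm1}$ and the $\pr_i$.
\end{lemma}

\begin{proof}
Regard the entry $(x_a^{\pm1})_{ij}$ as an arrow from $j$ to $i$. By orthogonality, it is a unit multiple of $(x_a^{\mp1})_{-j,-i}$, so we may also read it as an arrow from $-i$ to $-j$. Take a monomial of degree $0$ in the entries, and a path from $j$ to $i\ne j$ formed from some of its factors. Reversing the path if necessary, assume that $i\ne0$. The unused factors have total degree $e_j-e_i$, so one of them can be read as an arrow leaving $i$. Thus the monomial is a product of closed paths, and each closed path is a trace of the stated form.
\end{proof}

Let $\cS\subset\End(\sS\otimes A)$ be the $R^+$-algebra generated by the $x_a^{\pm1}$ and the $\pr_\mu$. Put $R'=\tr_\sS(\cS)$, which is an $R^+$-submodule of $R$. The following proposition is the algebraic core of the paper.

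\begin{proposition}\label{local}
Let $\kappa$ be $\Qlb$ or $\Flb$, let $\bar x\in\hG^m(\kappa)$, and let $H$ be the Zariski closure of the group generated by $T(\kappa)$ and the $\bar x_a$. Suppose that $H/H^\circ$ is cyclic. Then, for every $b\in R$, there is an element $y\in R^+$ with $y(\bar x)\ne0$ and $yb\in R'$.
\end{proposition}

\begin{proof}
The ideal $\{y\in R^+:yb\in R'\}$ commutes with flat base change. We may therefore extend scalars to $\cO'=\Qlb$ or $\cO'=W(\Flb)$, according to $\kappa$. We then localise all our $R^+$-modules at the maximal ideal defined by $\bar x$, keeping the same notation. We must prove that $R'=R$.

Let $\cW$ be the group of words in the $x_a^{\pm1}$ and the elements of $T(\cO')$. Each $h\in\cW$ has a parity, namely that of its entries on $\sS$, and a specialisation $\bar h\in H(\kappa)$. It acts on $\sS$ by an element of $\cS$. Let $\cW_0$ be the normal closure of $T(\cO')$ in $\cW$. Its image in $H$ is generated by tori, so it is closed and connected. It is normalised by a dense subgroup, so it contains every $H$-conjugate of $T$. Since $T$ is a Cartan subgroup of $H^\circ$, the image is $H^\circ(\kappa)$.

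\emph{Step 1: root coordinates.} Let $\mathfrak l$ be the set of elements of $\mathfrak{so}_{2n+1}\otimes A^+$ that act on $\sS$ by elements of $\cS$. It is a Lie algebra over $R^+$, it is normalised by $\cW$, and it contains the diagonal Cartan subalgebra $\mathfrak t$. Applying the maps $X\mapsto\sum_\mu\pr_{\mu+\alpha}X\pr_\mu$, we see that
$$\mathfrak l=(\mathfrak t\otimes R^+)\oplus\bigoplus_\alpha L_\alpha X_\alpha,$$
where $L_\alpha\subset A^+$ is an $R^+$-module of elements of degree $\alpha$. We have
\begin{equation}\label{merge}
L_\alpha L_{-\alpha}\subset R^+,\qquad L_\alpha L_\beta\subset L_{\alpha+\beta}\quad\text{if $\alpha+\beta$ is a root},
\end{equation}
the second inclusion coming from the Lie bracket.

Let $B$ be the graded $R^+$-algebra generated by the $L_\alpha$. Its part of degree $\alpha$ is $L_\alpha$, for every root $\alpha$. Indeed, suppose that $\alpha$ is a sum of $k\geq2$ roots. Either two of them have negative inner product, or else $2\geq|\alpha|^2\geq k$ and $k=2$. In both cases, \eqref{merge} allows us to reduce $k$.

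Let $\cM\subset\End(V\otimes A)$ be the associative $R^+$-algebra generated by $\mathfrak l$. It is normalised by $\cW$ and its elements have entries in $B$. It contains the $\pr_i$, which are polynomials in elements of $\mathfrak t$, and hence it contains the image of $\cW_0$. If $e_i-e_j$ is a root $\alpha$, then the $(i,j)$ entries of the elements of $\cM$ form exactly the module $L_\alpha$.

\emph{Step 2: monomial matrices.} Suppose that $h\in\cW$ specialises to an element that normalises $T$, with image $w\in W$. The product $h_{wi,i}(h^{-1})_{i,wi}$ lies in $R^+$ and takes the value $1$ at $\bar x$. So $h_{wi,i}$ is a unit of $A$. In the same way, every entry $h_{w\mu,\mu}$ on $\sS$ is a unit. On $V$, put
$$n_h=\sum_i\pr_{wi}\,h\,\pr_i,\qquad a_h=n_hh^{-1}=\sum_i\pr_{wi}\,(h\pr_ih^{-1})\in\cM.$$
The matrix $a_h$ specialises to $1$, and its characteristic polynomial has coefficients in $R^+$. By the Cayley--Hamilton theorem, $a_h\in\cM^\times$. Thus $h=a_h^{-1}n_h$, and the monomial matrix $n_h$ normalises $\cM$.

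If $\bar h=1$, then $n_h$ is diagonal with entries in $R^+$, so $h\in\cM$. Since $\cW_0$ surjects onto $H^\circ(\kappa)$, every $h$ with $\bar h\in H^\circ$ lies in $\cM$.

Choose $g\in\cW$ such that $\bar g$ generates $H/H^\circ$. Multiplying by an element of $\cW_0$, we may assume that $\bar g$ normalises $T$. From now on, $w$ denotes its image in $W$. Let $\mathcal U\subset A^\times$ be the group generated by the entries $g_{wi,i}$. The degrees of its elements form the lattice $\Lambda_w=(w-1)\Z^n$. Each $x_a$ is the product of a power of $g=a_g^{-1}n_g$ and an element of $\cM$, and $n_g$ normalises $\cM$. Therefore
\begin{equation}\label{shift}
A^+=B[\mathcal U],\qquad L_{w\alpha}=u_\alpha L_\alpha\quad\text{for some }u_\alpha\in\mathcal U.
\end{equation}

\emph{Step 3: generators.} Fix a parity $\epsilon$, and let $R^\epsilon$ be the corresponding part of $R$. Choose $h\in\cW$ of parity $\epsilon$. After multiplying by a power of $g^2$ and an element of $\cW_0$, we have $\bar h=1$ or $\bar h=\bar g$. In the first case, $h_{\mu\mu}=\tr_\sS(\pr_\mu h)$ is a unit of degree $0$ and parity $\epsilon$, so $R^\epsilon=R^+h_{\mu\mu}\subset R'$.

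Assume then that $\bar h=\bar g$. Call a family of roots $(\alpha_1,\ldots,\alpha_k)$ \emph{admissible} if $\sum\alpha_i\equiv\mu-w\mu\pmod{\Lambda_w}$. This condition is independent of the spin weight $\mu$. For an admissible family, there is a unit $\eta\in h_{w\mu,\mu}\,\mathcal U$ of degree $-\sum\alpha_i$, and we put
$$R(\alpha_1,\ldots,\alpha_k)=\eta\,R^+L_{\alpha_1}\cdots L_{\alpha_k}\subset R^\epsilon.$$
Any other unit with the same degree and parity as $\eta$ gives the same module. The part of $A$ of parity $\epsilon$ is $h_{w\mu,\mu}A^+$, so these modules span $R^\epsilon$ by \eqref{shift}.

By \eqref{merge} and \eqref{shift}, each of the following moves preserves admissibility and can only enlarge the module:
\begin{itemize}
\item replacing a member $\alpha$ by $w^a\alpha$, which we call a \emph{shift};
\item replacing two members by their sum, if it is a root;
\item deleting members whose sum lies in $\Lambda_w$.
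\end{itemize}
It is therefore enough to treat a family that cannot be shortened by any sequence of moves.

\emph{Step 4: reduced families.} Consider the orbits of $w$ on $\{\pm e_1,\ldots,\pm e_n\}$. Call an orbit $o$ \emph{symmetric} if $o=-o$. The group $\Z^n/\Lambda_w$ has one summand $\Z/2$ for each symmetric orbit, and one summand $\Z$ for each pair $\{o,-o\}$ of other orbits.

Choose an element $e_o$ of each symmetric orbit $o$, and let $|o|=2d_o$. Choose one orbit $o'$ from each of the other pairs. Then
\begin{equation}\label{mu}
\mu=\frac12\sum_{o}(e_o+we_o+\cdots+w^{d_o-1}e_o)+\frac12\sum_{o'}\sum_{e\in o'}e\qquad\text{satisfies}\qquad\mu-w\mu=\sum_oe_o.
\end{equation}
So a family is admissible exactly when its sum is $1$ in every summand $\Z/2$ and $0$ in every summand $\Z$.

A root is a sum of one or two vectors $\pm e_i$, which we call its \emph{ends}. Call two ends \emph{opposite} if they lie in orbits $o$ and $-o$, allowing $o=-o$. We claim that no two ends in our family are opposite.

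A member with two opposite ends lies in $\Lambda_w$ and could be deleted. Suppose that two different members have opposite ends. After a shift, they are $\alpha=e+e'$ and $\beta=-e+e''$, where $e'$ or $e''$ may be zero. Their sum is a root or zero, and the family can be shortened, unless $e'=e''\ne0$. If the orbit of $e'$ is symmetric, then $\alpha+\beta=2e'\in\Lambda_w$, and both can be deleted. Otherwise, admissibility gives an end opposite to $e'$. It belongs to a third member, since neither $\alpha$ nor $\beta$ has two opposite ends. After a shift, this member is $-e'+e'''$. Its sums with $\alpha$ and $\beta$ are $e+e'''$ and $-e+e'''$, and at least one of these is a root or zero. Again the family can be shortened, which proves the claim.

By the claim and admissibility, there is exactly one end $e_o$ in each symmetric orbit, and there are no other ends. For the corresponding $\mu$ in \eqref{mu}, we have $\mu-w\mu=\sum\alpha_i$. The $\alpha_i$ involve disjoint sets of coordinates, so $X_{\alpha_1}\cdots X_{\alpha_k}$ maps the $w\mu$-weight space of $\sS$ isomorphically onto the $\mu$-weight space. For $\xi_i\in L_{\alpha_i}$, the element
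$$\tr_\sS\big(\pr_\mu\,(\xi_1X_{\alpha_1})\cdots(\xi_kX_{\alpha_k})\,h\big)\in R'$$
is therefore equal to $h_{w\mu,\mu}\,\xi_1\cdots\xi_k$, up to a unit of $\cO$. Hence $R(\alpha_1,\ldots,\alpha_k)\subset R'$.
\end{proof}

\subsection{A uniform denominator}

To verify the hypothesis of Proposition~\ref{local}, we use the class function
$$c(x)=\det\Big(\sum_{a=0}^{|W|-1}x^a\otimes x^{|W|-1-a}\;\Big|\;V\otimes V\Big).$$
Its value at $1$ is a power of $|W|$, and hence a unit. It vanishes whenever the ratio of two eigenvalues of $\std x$ is a non-trivial $|W|$-th root of unity.

\begin{lemma}\label{neat}
Let $\kappa$ be $\Qlb$ or $\Flb$, and let $H$ be a closed subgroup of $\SO_{2n+1}$ over $\kappa$ that contains a maximal torus. If $x\in H(\kappa)$ and $c(x)\ne0$, then $x\in H^\circ$.
\end{lemma}

\begin{proof}
The group $H/H^\circ$ is a subquotient of $W$, so its order is invertible in $\kappa$. Hence the unipotent part of $x$ lies in $H^\circ$, and we may assume that $x$ is semisimple. Then $x$ normalises a maximal torus $T'$ of $H^\circ$ \cite[Theorem 7.5]{Ste}, and permutes the $2n+1$ weight lines of $T'$ in $V$. A cycle of length $d>1$ would give two eigenvalues whose ratio is a primitive $d$-th root of unity, with $d$ dividing $|W|$. So the permutation is trivial and $x\in T'$.
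\end{proof}

Fix integers $m_1,\ldots,m_r$. Write a point of $\hG^{3r+1}$ as $x=(\gamma_1,\ldots,\gamma_r,g,\varphi_1,\ldots,\varphi_r,t_1,\ldots,t_r)$, and define the trace polynomial
$$\mathbf c(x)=\prod_{i=1}^rc(t_i)\,c(\varphi_i^{-1}g^{-m_i}\gamma_i).$$

\begin{proposition}\label{denominator}
Let $b\in\cO[\hG^r]^{\hG}$. There exist an integer $k\geq0$ and a Laurent polynomial $\Phi(z,x)$ in $z$, whose coefficients are trace polynomials, such that
$$\delta(\zeta)^k\,\mathbf c(x)^k\,b(\gamma_1,\ldots,\gamma_r)=\Phi(\zeta,x)$$
for all $\zeta\in\Qlb^\times$ and $x\in\hG^{3r+1}(\Qlb)$ that satisfy the following conditions:
\begin{enumerate}
\item $\delta(\zeta)\,\mathbf c(x)\neq0$;
\item each $t_i$ is conjugate to $\nu(\zeta)$, and $\std\varphi_i$ commutes with $\std t_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $m=3r+1$ and put $A'=A^+[z^{\pm1},1/(\delta(z)\mathbf c)]$, where $z$ has degree $0$. Let $I\subset A'$ be the ideal that imposes the following equations on $V$: $t_1$ equals $\nu(z)$, each $t_i$ has the characteristic polynomial of $\nu(z)$, and $\varphi_i$ commutes with $t_i$. This ideal is homogeneous. Let $J=\{y\in R^+:yb\in R'\}$.

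We claim that $I+JA'=A'$. If not, this ideal vanishes at a point with values in $\kappa=\Qlb$ or $\Flb$, which we lift to $\bar x\in\hG^m(\kappa)$. Let $H$ be the image in $\SO_{2n+1}$ of the group in Proposition~\ref{local}; the two groups have the same component group. By Lemma~\ref{neat}, the images of $t_i$ and of $\varphi_i^{-1}g^{-m_i}\gamma_i$ lie in $H^\circ$. The image of $t_i$ has distinct eigenvalues, so it lies in a maximal torus of $H^\circ$, and this torus is its centraliser in $\SO_{2n+1}$. Hence the image of $\varphi_i$ lies in $H^\circ$ too. It follows that $H/H^\circ$ is generated by $g$. By Proposition~\ref{local}, $J$ does not vanish at $\bar x$, which proves the claim.

Taking parts of degree $0$, we find that $1\equiv\sum u_jy_j\pmod I$, with $y_j\in J$ and $u_j\in R^+[z^{\pm1},1/(\delta(z)\mathbf c)]$. Let $(\zeta,x)$ be as in the statement, and conjugate $x$ so that $t_1=\nu(\zeta)$. Then $b=\sum u_j\cdot(y_jb)$ at $(\zeta,x)$. By Lemma~\ref{even} and the definition of $R'$, the right-hand side is built from spinor norms and from traces of products of the variables, their inverses and the projections $\pr_i$ or $\pr_\mu$. By Lagrange interpolation, each projection is given by a fixed polynomial in $t_1$ with coefficients in $\cO[z^{\pm1},1/\delta(z)]$, evaluated at $z=\zeta$. We substitute these polynomials and clear denominators.
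\end{proof}

\section{Excursion operators}

\subsection{Removing the denominator}

\begin{proposition}\label{integral}
Let $K$ be a tame level, let $b\in\cO[\hG^r]^{\hG}$ and let $\gamma\in\Gamma^r$. The function $\pi\mapsto b(\rho_\pi(\gamma))$ belongs to $\cE(K)$.
\end{proposition}

\begin{proof}
We may assume that $b$ has a well-defined parity. We will construct an $\cO[G_\ell]$-linear endomorphism $\mathbf B$ of $\cC(K)$ such that
\begin{equation}\label{goal}
\mathbf B\circ\tau(\gamma_0,\gamma)=\tau'(\gamma_0,\gamma)
\end{equation}
for all $\gamma_0\in\Gamma$ and all trace polynomials with $\tau b=\tau'$. By Lemma~\ref{ratio}, $\mathbf B$ then acts on each $\cC(K)[\pi]$ by $b(\rho_\pi(\gamma))$. It is enough to construct such an endomorphism of $\cC(K)/\ell^s$ for every $s$. Indeed, these endomorphisms preserve the finite modules of $U_m$-invariants, so a subsequence of them converges.

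\emph{Step 1: choices independent of $s$.} By Lemma~\ref{ring}, there is a finite Galois extension $L/F$, unramified outside $S(K)$, such that $c(x)\in\cE(K)^\times$ for all $x\in\Gal(\overline F/L)$. The extension $L_0=L\cap F(\mu_{\ell^\infty})$ of $F$ is cyclic, because $\ell$ is odd. Choose $g\in\Gamma$ that generates its Galois group, and integers $m_i$ such that $g^{-m_i}\gamma_i$ is trivial on $L_0$. Let $k$ and $\Phi$ be given by Proposition~\ref{denominator}, and put $\Psi(z)=\delta(z)^{k+1}$.

\emph{Step 2: auxiliary primes.} Fix $s$. The ring $(\cO/\ell^s)[[z-1]]/(\Psi)$ is finite, and $z$ has $\ell$-power order in it. So $\Sigma(z)=1+z+\cdots+z^{\ell^j-1}$ vanishes in this ring if $j$ is large. Fix such a $j\geq1$, and let $\Delta$ be the cyclic group of order $\ell^j$ with generator $z$. There is a polynomial $\Xi$ with
\begin{equation}\label{norm}
\Sigma(z)=\Psi(z)\,\Xi(z)\quad\text{in }(\cO/\ell^s)[\Delta].
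\end{equation}

By the Chebotarev density theorem, there are distinct places $q_{a,i}\notin S(K)$, for $a\in\{1,2\}$ and $1\le i\le r$, with Frobenius elements $\varphi_{a,i}\in\Gamma$ that are trivial on $F(\mu_{\ell^j})$ and agree with $g^{-m_i}\gamma_i$ on $L$. Their norms are $1$ modulo $\ell^j$. For each $q=q_{a,i}$, fix a surjection $k_q^\times\to\Delta$. In the decomposition group containing $\varphi_{a,i}$, choose an element $t_{a,i}$ of a pro-$\ell$ subgroup of inertia that maps to $z\in\Delta$. Put $x_a=(\gamma,g,(\varphi_{a,i})_i,(t_{a,i})_i)\in\Gamma^{3r+1}$.

Let $K_0\subset K$ be the subgroup with Iwahori level at these $2r$ places. For each $a$, take the product of the maps $\mathrm{Iw}_q\xrightarrow{\nu}k_q^\times\to\Delta$ over the places $q=q_{a,i}$. This gives a surjection $K_0\to\Delta^2$; let $K_1$ be its kernel. The generators $z_1,z_2$ of $\Delta^2$ act on $\cC(K_1)$ and commute with $\cE(K_1)$.

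By the choice of $L$, the elements $\mathbf c(x_a)\in\cE(K_1)$ restrict to units of $\cE(K)$. The idempotent $e=\lim_m(\mathbf c(x_1)\mathbf c(x_2))^{m!}$ of $\cE(K_1)$ is therefore the identity on $\cC(K)$, and $e\,\mathbf c(x_a)$ is invertible in the ring $e\,\cE(K_1)$. Define
$$\Phi_a=\delta(z_a)\,\Phi(z_a,x_a)\,(e\,\mathbf c(x_a))^{-k}\in e\,\cE(K_1)[\Delta^2].$$

\emph{Step 3: the eigenvalues of $\Phi_a$.} Let $\pi\in\cX(K_1)$, and consider a non-zero eigenspace of $(z_1,z_2)$ in $\cC(K_1)[\pi]$, with eigenvalues $(\zeta_1,\zeta_2)$. We claim that $\Phi_a$ acts on it by
$$e(\pi)\,\Psi(\zeta_a)\,b(\rho_\pi(\gamma)).$$
This is clear if $e(\pi)=0$ or $\delta(\zeta_a)=0$. Otherwise, we check condition (2) of Proposition~\ref{denominator} for $\rho_\pi(x_a)$. By Theorem~\ref{KS}(3), $\std\rho_\pi(t_{a,i})$ has the same eigenvalues as $\std\nu(\zeta_a)$. These are distinct, so the two elements are conjugate. Since $\rho_\pi(t_{a,i})$ has spinor norm $1$ and lies in a pro-$\ell$ group, it is conjugate to $\nu(\zeta_a)$. Wild inertia at $q_{a,i}$ acts on $V$ by unipotent elements of finite order, and hence trivially. As the norm of $q_{a,i}$ is $1$ modulo $\ell^j$, it follows that $\std\rho_\pi(\varphi_{a,i})$ commutes with $\std\rho_\pi(t_{a,i})$. This proves the claim.

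By Proposition~\ref{density}, we obtain the identities
\begin{equation}\label{koszul}
\Psi(z_2)\,\Phi_1=\Psi(z_1)\,\Phi_2,\qquad\Phi_1\,\tau=\Psi(z_1)\,e\,\tau'
\end{equation}
on all of $\cC(K_1)$. Here $\tau$ and $\tau'$ are as in \eqref{goal}, evaluated at $(\gamma_0,\gamma)$.

\emph{Step 4: descent.} By \eqref{norm} and \eqref{koszul}, on $\cC(K_1)/\ell^s$ we have
$$\mathbf D:=\Xi(z_1)\,\Sigma(z_2)\,\Phi_1=\Sigma(z_1)\,\Xi(z_2)\,\Phi_2,\qquad\mathbf D\,\tau=\Sigma(z_1)\Sigma(z_2)\,e\,\tau'.$$
The first expression for $\mathbf D$ is killed by $z_2-1$, and the second by $z_1-1$. So $\mathbf D$ factors through the $\Delta^2$-coinvariants and takes values in the $\Delta^2$-invariants.

The group $\Delta^2$ acts freely on the profinite set $G(F)\backslash G(\A_F^\infty)/K_1$, because $G(F)$ injects into $G_\ell$. Hence $\Sigma(z_1)\Sigma(z_2)$ maps the coinvariants of $\cC(K_1)/\ell^s$ isomorphically onto the invariants $\cC(K_0)/\ell^s$. We can therefore write $\mathbf D=\mathbf B'\circ\Sigma(z_1)\Sigma(z_2)$ for a unique endomorphism $\mathbf B'$ of $\cC(K_0)/\ell^s$. It is $\cO[G_\ell]$-linear and satisfies $\mathbf B'\tau=e\tau'$.

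Finally, $[K:K_0]\equiv|W|^{2r}\pmod\ell$ is a unit, so averaging over $K$ gives a projection $\cC(K_0)\to\cC(K)$. We restrict $\mathbf B'$ to $\cC(K)/\ell^s$ and compose with this projection. The result satisfies \eqref{goal}, because $\tau$ and $\tau'$ preserve $\cC(K)$ and $e$ is the identity there.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Theta(b)(\gamma)$ act on $\cC(K)$ by the element of $\cE(K)$ given by Proposition~\ref{integral}. By Lemma~\ref{ring}(2), these operators define a $G(\A_F^\infty)$-equivariant endomorphism of $\cC$. The pseudocharacter relations, continuity and the assertions at $v\notin S(K)$ hold at every $\pi\in\cX(K)$. By Lemma~\ref{ring}(1), they hold in $\cE(K)$.

Suppose that $\Theta'$ has the same properties, even if only at almost all $v$ for each $K$. By continuity and the Chebotarev density theorem, $\Theta'$ agrees with $\Theta$ on class functions, and hence on trace polynomials. So $\Theta'(b)(\gamma)$ satisfies \eqref{goal}. By Lemma~\ref{ratio} and Proposition~\ref{density}, $\Theta'=\Theta$.
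\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomposition}]
The space of forms of a given weight and level is finite-dimensional, so it is the sum of the generalised eigenspaces of the commuting operators $\Theta(b)(\gamma)$. Each system of eigenvalues is a continuous pseudocharacter over $\Qlb$, unramified outside $S(K)$, and so it comes from a unique parameter. This gives the decomposition. The same argument applies to $\cC\otimes\Flb$. Part (1) holds because the Hecke operators act semisimply on $\cA$.

For (2), let $[\chi]$ denote multiplication by $\chi\circ\simil$. If $b$ has parity $\epsilon$, put
$$\Theta'(b)(\gamma)=\prod_i\chi(\gamma_i)^{\epsilon_i}\cdot[\chi]^{-1}\,\Theta(b)(\gamma)\,[\chi].$$
This is again a continuous pseudocharacter whose values are $G(\A_F^\infty)$-equivariant. Twisting by $\chi\circ\simil$ multiplies $c_v(\pi)$ by $\chi(\Frob_v)$, so $\Theta'(f)(\Frob_v)=h_{f,v}$ for almost all $v$. By uniqueness, $\Theta'=\Theta$, and (2) follows.

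In (3), we have $\cN\circ\sigma=\cN\circ\sigma'$, and the semisimple orthogonal representations $\std\sigma$ and $\std\sigma'$ are isomorphic. Their dimension is odd, so they are conjugate in $\SO_{2n+1}$. Hence $\sigma'=\sigma\otimes\chi$ for some $\chi:\Gamma\to\{\pm1\}$, and (2) applies.
\end{proof}

\subsection{An example}\label{example}

\begin{proposition}
For $n=4$, there exist $F$, $G$ and two distinct parameters $\sigma,\sigma'$ such that $\cA_\sigma$ and $\cA_{\sigma'}$ are non-zero and $f\circ\sigma=f\circ\sigma'$ for every class function $f$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the group of permutations $x\mapsto ax+a'$ of $\Z/8$ with $a\in\{1,3\}$. It has four characters of order at most $2$, and a central involution $\iota:x\mapsto x+4$. Every non-trivial element of $\Omega$ has an $\iota$-stable cycle. This is clear for translations. If $a=3$ and $a'$ is odd, then the square is $\iota$. If $a=3$ and $a'$ is even, then $3x+a'=x+4$ has a solution.

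The centraliser of $\iota$ in the symmetric group is the Galois group of a generic CM field of degree $8$. So there is a CM Galois extension $\widetilde L$ of a totally real field $F$, with group $\Omega$, in which $\iota$ is complex conjugation. After a totally real, linearly disjoint base change, we may assume that $\widetilde L/F$ is unramified at all finite places and that $[F:\Q]$ is even. We can then take $G$ to be split at all finite places.

Let $L$ be the fixed field of the stabiliser of $0\in\Z/8$, and let $L^+$ be its maximal totally real subfield. Choose an unramified Hecke character $\psi$ of $L$ that is trivial on $\A_{L^+}^\times$ and has archimedean components $(z/\bar z)^{a_u}$, where the $a_u$ are distinct positive multiples of the number of roots of unity in $L$. Then $\mathrm{Ind}_L^F\psi$ is irreducible and orthogonal, and its determinant $\eta$ is the sign character of $\Omega$, which is non-trivial. Since $L/F$ is a tower of quadratic extensions, it corresponds to a cuspidal representation $\Pi$ of $\GL_8(\A_F)$ \cite{AC}.

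We apply Ta\"ibi's multiplicity formula \cite{Tai} to the simply connected cover of $G$ and the generic parameter $\Pi\boxplus\eta$, whose centraliser has order $2$. A member of the packet is automorphic if the product of its local characters is trivial on this centraliser. Both local characters occur at a finite place with $\eta(\Frob_v)=-1$, so some member is automorphic. Its central character is trivial: the finite components are constituents of unramified principal series, and the entries of each highest weight have even sum. It therefore occurs in the restriction of an automorphic representation of $G(\A_F)$. So there is a parameter $\sigma$ with $\cA_\sigma\ne0$ and $\std\sigma\cong\mathrm{Ind}_L^F\psi\oplus\eta$, where we now regard $\psi$ as an $\ell$-adic character.

Over $\widetilde L$, the induced representation is a sum of eight distinct characters. The corresponding lines are isotropic, and are paired according to $\iota$. Let $x\in\Gamma$ be non-trivial on $\widetilde L$, and let $v\neq0$ lie in a line that belongs to an $\iota$-stable cycle of $x$, of length $2d$. Then $\langle x^dv,x^{2d}v\rangle=\langle v,x^dv\rangle\ne0$, so $x^{2d}v=v$. Hence $\std\sigma(x)$ has eigenvalue $-1$, and $\tr_\sS\sigma(x)=0$ by \eqref{spintrace}. Every odd class function is a multiple of $\tr_\sS$. So $\sigma$ and $\sigma\otimes\chi$ agree on all class functions, for each of the four characters $\chi:\Omega\to\{\pm1\}$.

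If $\sigma\otimes\chi=h\sigma h^{-1}$, then $\std h$ centralises $\std\sigma$ and determines $\chi$. This centraliser has order $2$, so $\sigma'=\sigma\otimes\chi$ differs from $\sigma$ for some $\chi$. By Theorem~\ref{decomposition}(2), $\cA_{\sigma'}\ne0$.
\end{proof}

\subsection{Limits of the construction}

We do not prove that the excursion operators act semisimply on $\cA$, or that the decomposition is independent of $\ell$ and of the isomorphism $\Qlb\cong\mathbb{C}$. The hypothesis $\ell>n$ makes $|W|$ invertible, which we use in Lemma~\ref{neat}, in the choice of $L$, and to remove the auxiliary Iwahori level. Definiteness ensures that completed cohomology is a single module, free over the diamond operators. For the split group it would be replaced by a complex, to which the proof of Proposition~\ref{integral} does not apply.

\end{document}
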